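\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[hcentering, vcentering, total={5.9in, 8.4in}]{geometry}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Leg}{\mathcal{L}}
\newcommand{\OB}{\mathbf{OB}}
\newcommand{\std}{\operatorname{std}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Emb}{\operatorname{Emb}}
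\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\hq}{/\!\!/}

\begin{document}

\title{The Giroux correspondence in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a parametric version of the Giroux correspondence in dimension three. The classifying space of the category of abstract open books and positive stabilizations is weakly equivalent to the disjoint union of the classifying spaces of the contactomorphism groups of all closed contact $3$-manifolds. The space of contact structures on a closed $3$-manifold is weakly equivalent to the poset of its fiber surfaces, ordered by positive Hopf plumbing. Both statements also hold relative to a link. As a consequence, the homotopy type of the space of Legendrian embeddings into any closed contact $3$-manifold, tight or overtwisted, is described by discrete categories of curves and mapping classes on surfaces.
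\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Up to isotopy, $3$-dimensional contact topology is a part of the theory of surfaces. By the Giroux correspondence \cite{Giroux}, a closed contact $3$-manifold is the same thing as a mapping class of a surface with boundary, taken up to positive stabilization. Detailed proofs were given recently by Breen--Honda--Huang \cite{BHH} and Licata--V\'ertesi \cite{LV}. A relative version, due to Honda--Kazez--Mati\'c \cite{HKM}, applies to the complements of Legendrian links.

These are statements about sets of path components. The spaces themselves have been understood one class of examples at a time. Eliashberg and Mishachev \cite{EM} determined the homotopy type of the contactomorphism group of the standard sphere. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} treated standard handlebodies, the standard Legendrian unknot and Legendrian circle bundles, the last of these building on Giroux--Massot \cite{GM}. Fern\'andez and Min \cite{FM} described the Legendrian embedding spaces of sufficiently positive cables and positive Seifert fibered links with maximal Thurston--Bennequin number. See also \cite{FME} for connected sums and \cite{Kalman, MA, CN} for loops and spheres of Legendrians. The computations of \cite{FMP, FM} cut the manifold along disks and annuli on which only one dividing set can occur. A typical manifold or link complement, for instance a hyperbolic one, has no essential disks or annuli at all. This leads to the following question.

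\begin{question}\label{q:main}
Is there a combinatorial description of the homotopy types of contactomorphism groups, spaces of contact structures and Legendrian embedding spaces that is valid for every closed $3$-manifold and every link?
\end{question}

In this article we show that the answer is \emph{positive}, and that the objects in Giroux's theorem already suffice. One only has to keep the stabilizations as the morphisms of a category, instead of using them to generate an equivalence relation.

\subsection{Main results}

An \emph{open book} is a pair $(S,h)$, where $S$ is a compact connected oriented surface with non-empty boundary and $h$ is a mapping class of $S$ relative to $\partial S$. We always assume $\chi(S)<0$, which only discards the disk and the annulus. For an orientation preserving embedding $i\colon S\to S'$, we write $i_*h$ for the extension of $i\circ h\circ i^{-1}$ by the identity.

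\begin{definition}\label{def:OB}
Let $(S,h)$ and $(S',h')$ be open books and $i\colon S\to S'$ an orientation preserving embedding.
\begin{itemize}
\item $i$ is an \emph{isomorphism} if it is a diffeomorphism and $h'=i_*h$.
\item $i$ is an \emph{elementary stabilization} if $S'$ is obtained by attaching a $1$-handle to $i(S)$ and $h'=\tau_c\circ i_*h$, where $\tau_c$ is the right-handed Dehn twist about a simple closed curve that crosses the cocore once.
\item $i$ is a \emph{stabilization} if it is isotopic, through embeddings, to a composition of isomorphisms and elementary stabilizations.
\end{itemize}
For $n\geq0$, the category $\OB_n$ has as objects the triples $(S,h,\ell)$, where $(S,h)$ is an open book and $\ell$ is an embedding of $n$ ordered circles into the interior of $S$ such that every component of $S\setminus\ell$ meets $\partial S$. Its morphisms are the stabilizations $i$ with $i\circ\ell=\ell'$, up to isotopy through such embeddings. We write $\OB=\OB_0$.
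\end{definition}

These are ordinary categories, with countably many isomorphism classes of objects and countable sets of morphisms.

\subsubsection{Contactomorphism groups}
For a Legendrian link $L$ in $(M,\xi)$, let $\Cont(M,\xi;L)$ be the group of contactomorphisms that are the identity near $L$.

\begin{theorem}\label{thm:moduli}
For every $n\geq0$ there is a weak homotopy equivalence
\[
B\OB_n\simeq\bigsqcup_{(M,\xi,L)}B\Cont(M,\xi;L),
\]
where the union runs over the isomorphism classes of closed connected contact $3$-manifolds with a parametrized $n$-component Legendrian link. In particular,
\[
B\OB\simeq\bigsqcup_{(M,\xi)}B\Cont(M,\xi).
\]
\end{theorem}

On path components, the last equivalence is the classical correspondence. In general it says that a bundle of contact $3$-manifolds over a finite complex is specified, after subdivision, by an open book for each vertex and a stabilization for each edge, such that the triangles commute. The simplices of higher dimension carry no further data.

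We denote by $\OB_n(M,\xi)$ the full subcategory of $\OB_n$ whose open books support $(M,\xi)$. For example, Theorem~\ref{thm:moduli} and \cite{EM} give $B\OB(\NS^3,\xi_{\std})\simeq B\U(2)$. On fundamental groups we obtain a description of all contact mapping class groups.

\begin{corollary}\label{cor:mcg}
Let $(S,h,\ell)$ be an object of $\OB_n$ that represents $(M,\xi,L)$. Then $\pi_0\Cont(M,\xi;L)$ is the fundamental group of $\OB_n$ at this object. Each of its elements has the form $j^{-1}i$ for two stabilizations $i,j\colon(S,h,\ell)\to(S',h',\ell')$ with the same target.
\end{corollary}

\subsubsection{Spaces of contact structures}
Let $M$ be a closed oriented $3$-manifold. A \emph{fiber surface} is a page $S\subset M$, with $\chi(S)<0$, of an open book decomposition of $M$. We denote its monodromy by $h_S$. We write $S\leq S'$ if $S\subset S'$ and the inclusion is a stabilization $(S,h_S)\to(S',h_{S'})$. In other words, up to collars, $S'$ is obtained from $S$ by plumbing positive Hopf bands. Let $\F(M)$ be the resulting poset. Its elements are actual surfaces, not isotopy classes, and it carries no topology.

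More generally, let $L\subset M$ be a framed link, possibly empty. Fix coordinates $(q,p,t)\in\NS^1\times\R^2$ around each component, and put
\[
\alpha_0=dt+p\,dq,\qquad A=\{t=0\},
\]
so that $A$ gives the framing and is oriented by $d\alpha_0$. Let $\C(M;L)$ be the space of contact structures that equal $\ker\alpha_0$ near $L$. Let $\F(M;L)\subset\F(M)$ consist of the surfaces $S$ that contain a neighborhood of $L$ in $A$ and for which every component of $S\setminus L$ meets $\partial S$.

\begin{theorem}\label{thm:poset}
There is a weak homotopy equivalence $\C(M;L)\simeq B\F(M;L)$. In particular, the space of all contact structures on $M$ is weakly equivalent to $B\F(M)$.
\end{theorem}

The space $\C(M;L)$ is the space of contact structures on the complement of $L$ that is studied in \cite{FM}, with all of its components. Thus the $C$-property of \cite{FM}, which implies an injective $h$-principle for a Legendrian link in $\NS^3$, holds exactly when the corresponding component of $\F(\NS^3;L)$ is contractible.

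\subsubsection{Legendrian embeddings}
Let $\Leg_n(M,\xi)$ be the space of Legendrian embeddings of $n\geq1$ circles into $(M,\xi)$, of all link types and with all classical invariants.

\begin{corollary}\label{cor:Leg}
For every closed connected contact $3$-manifold there is a homotopy fiber sequence
\[
\Leg_n(M,\xi)\longrightarrow B\OB_n(M,\xi)\longrightarrow B\OB(M,\xi),
\]
where the second map forgets the curves. For the standard sphere,
\[
\Leg_n(\NS^3,\xi_{\std})\simeq\U(2)\times B\OB_n(\NS^3,\xi_{\std}),
\]
and the second factor is equivalent to the space of long Legendrian links.
\end{corollary}

\subsubsection{The method}
We use two earlier results about contact structures. One is the contractibility of the space of tight contact structures on a standard handlebody \cite{EM,FMP}. The other is the relative Giroux correspondence without parameters, so we do not give a new proof of the classical theorem. We use no genericity theory for families of characteristic foliations.

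Instead, we make ``$S$ is a page for $\xi$'' into an open condition on $\xi$. This gives an open cover of the space of contact structures, and the handlebody theorem shows that the relevant intersections are contractible. It then remains to show that the pages of one contact structure form a contractible poset. This poset is not directed, since two pages may cross each other. We prove its contractibility together with that of all its relative versions, by an induction which gains one degree of connectivity at each step.

The idea of comparing two skeleta by enlarging both is Giroux's \cite{Giroux}. Microfibrations were brought into this subject in \cite{FMP}, and the covering arguments we use come from Segal \cite{Segal}, Weiss \cite{Weiss} and Galatius--Randal-Williams \cite{GRW}. Our induction is similar in spirit to the proof that the Ran space is contractible \cite{BD}.

\subsection*{Further questions}
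Our models are infinite, and we do not extract new numerical computations from them here. It would be useful to make them smaller. Two sequences of elementary stabilizations define the same morphism of $\OB$ whenever the resulting embeddings are isotopic.

\begin{question}
Can one replace this condition by a finite list of local relations without changing $\pi_1(B\OB)$?
\end{question}

The other question concerns higher dimensions, where no analogue of the handlebody theorem is available.

\begin{question}
Is there a version of Theorem~\ref{thm:moduli} for the Weinstein open books of \cite{BHH}, with a topological category in place of $\OB$?
\end{question}

\subsection{Notation and conventions}
The manifold $M$ is closed, connected and oriented. Contact structures are positive and cooriented, and they may be overtwisted.
\begin{itemize}
\item Surfaces are compact, oriented and smoothly embedded, and have no closed components. We write $\Int S=S\setminus\partial S$. An inclusion $S\subset S'$ respects orientations, and the two boundaries are allowed to touch.
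\item Spaces of maps, forms and surfaces have the $C^\infty$-topology. A space of objects that are standard near $L$ is the direct limit over neighborhoods of $L$, so a compact family is standard on a fixed neighborhood. We work with compactly generated spaces.
\item ``Equivalence'' and ``contractible'' are meant in the weak sense. A preordered set is contractible if its classifying space is.
\item $\|X_\bullet\|$ is the realization of a semi-simplicial space, and classifying spaces are formed in this way. A levelwise equivalence induces an equivalence of realizations \cite{ERW}. We write $X\hq G$ for a homotopy quotient.
\end{itemize}

\subsection*{Outline}
In Section~\ref{sec:pages}, we define ribbons and pages and state the results that we quote. In Section~\ref{sec:prescribed}, we show that the contact structures with a prescribed chain of pages form a contractible space. In Section~\ref{sec:posets}, we prove that the pages of a contact structure form a contractible poset. Finally, in Section~\ref{sec:proofs} we prove Theorems~\ref{thm:moduli} and~\ref{thm:poset} and their corollaries.

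\section{Ribbons and pages}\label{sec:pages}

In this section, we set up the relation between open books and contact structures in a form suited to families. A page will be a single surface, with no fibration or contact form attached to it.

\subsection{Fiber surfaces}
We need three elementary facts.
\begin{itemize}
\item[(F1)] An orientation preserving diffeomorphism between two fiber surfaces extends to an orientation preserving diffeomorphism of the ambient manifolds if and only if it conjugates the monodromies.
\item[(F2)] If $S'\subset M$ is a fiber surface and $i\colon(S,h)\to(S',h_{S'})$ is a stabilization, then $i(S)$ is a fiber surface in $M$ with monodromy $i_*h$.
\item[(F3)] If $S\leq S'$, then every component of $S'\setminus S$ meets $\partial S'$.
\end{itemize}
The first is immediate, and the second follows from it and Stallings' description of Hopf plumbing \cite{Stallings}. The third is clear when $S\subset\Int S'$, because $S'$ is built from $S$ with $1$-handles. The general case follows by pushing $S$ into the interior, since a component of $S'\setminus S$ whose closure touches $\partial S'$ contains points of $\partial S'$.

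\subsection{Ribbons}

\begin{definition}
A surface $S\subset(M,\xi)$, possibly empty or disconnected, is a \emph{ribbon} if $\xi$ has a contact form $\alpha$ such that $d\alpha>0$ on $S$ and $\alpha>0$ on $\partial S$.
\end{definition}

This is an open condition on the pair $(\xi,S)$. A subsurface of a ribbon is a ribbon as soon as its boundary is positively transverse. If $R\subset\Int S$ are ribbons, then every component of $S\setminus R$ meets $\partial S$, by Stokes' theorem.

Given any contact form $\alpha$ and an area form $\omega$ on $S$, the characteristic foliation is directed by the vector field $Y$ with $\iota_Y\omega=\alpha|_{TS}$. Other choices multiply $Y$ by a positive function. The surface $S$ is a ribbon if and only if $Y$ points outward along $\partial S$ and $\mathcal{L}_Y\omega'>0$ for some area form $\omega'$. Indeed, if $\omega'=f\omega$, then $\mathcal{L}_Y\omega'=d(f\alpha)|_{TS}$.

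On a ribbon, the flow $\varphi_s$ of $Y$ is defined for all $s\leq0$, and $\varphi_{-s}^*\omega$ tends to zero uniformly as $s\to\infty$. Hence the \emph{skeleton}
\[
\Sk(S)=\bigcap_{s\geq0}\varphi_{-s}(S)
\]
is a compact set of zero area. It consists of the points whose forward orbit stays in $S$.

\begin{lemma}\label{lem:union}
If the union of two ribbons is a smooth surface $W$ with positively transverse boundary, then $W$ is a ribbon.
\end{lemma}

\begin{proof}
Fix $\omega$ and $Y$ on $W$. Each of the two ribbons is invariant under the backward flow, so $\varphi_{-s}^*\omega\to0$ uniformly on $W$. Choose $t$ with $\varphi_{-t}^*\omega<\omega$, and put $\omega'=\int_0^t\varphi_{-s}^*\omega\,ds$. Then $\mathcal{L}_Y\omega'=\omega-\varphi_{-t}^*\omega>0$.
\end{proof}

\subsection{Pages}
Let $S$ be a ribbon and $\alpha$ a contact form with $d\alpha>0$ on $S$. Add a thin collar to obtain a ribbon $S^+$ with the same skeleton. The Reeb flow gives coordinates $S^+\times[-\delta,\delta]$ in which $\alpha=dt+\mu$, where $\mu$ is a Liouville form. If $Y$ is its Liouville field, then $Y+t\partial_t$ is a contact vector field. Rounding the corners, we obtain a \emph{standard neighborhood} $N$ of $S$ on whose boundary this field points outward. Thus $\partial N$ is convex, with dividing set $\partial S^+\times\{0\}$, and the backward flow contracts $N$ to $\Sk(S)$.

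\begin{definition}
A \emph{page} of $\xi$ is a fiber surface $S$ that is a ribbon and such that $\xi$ is tight on $M\setminus S$.
\end{definition}

If an open book supports $\xi$, then its pages, with a thin collar removed, are pages in this sense \cite{Torisu}. Conversely, Proposition~\ref{prop:chain} below shows that a page determines $\xi$ up to isotopy.

\begin{lemma}\label{lem:constant}
Let $S$ be a ribbon with standard neighborhood $N$.
\begin{itemize}
\item[(i)] $\xi$ is tight on $M\setminus S$ if and only if it is tight on $M\setminus\Int N$.
\item[(ii)] On the space of pairs $(\xi,S)$ such that $S$ is a ribbon for $\xi$, the property of being a page is locally constant.
\end{itemize}
\end{lemma}

\begin{proof}
The contraction of $N$ extends to a contact isotopy of $M$. Hence $M\setminus\Sk(S)$ is an increasing union of contactomorphic copies of $M\setminus\Int N$. Since $M\setminus\Int N\subset M\setminus S\subset M\setminus\Sk(S)$, this proves (i).

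For (ii), Gray stability allows us to keep $\xi$ fixed. If $S_1$ is close to $S$, then $S_1\subset\Int N$, and $S_1$ has a standard neighborhood $N_1$ close to $N$, so that $S\subset\Int N_1$. If $M\setminus S$ is tight, then so is $M\setminus\Int N_1$, and hence so is $M\setminus S_1$ by (i). The converse is symmetric.
\end{proof}

\subsection{Results on handlebodies and stabilizations}
In the next theorem, existence and uniqueness up to isotopy go back to Eliashberg's theorem on the ball \cite{Eliashberg}; see \cite{Torisu}. The contractibility is proved in \cite{FMP} using \cite{EM}; see also \cite[Theorem~2.7]{FM}.

\begin{theorem}[Fern\'andez--Mart\'inez-Aguinaga--Presas \cite{FMP}]\label{thm:handlebody}
Let $F$ be a connected surface with boundary and let $H$ be $F\times[-1,1]$ with rounded corners. Fix a germ of contact structure along $\partial H$ for which $\partial H$ is convex with dividing set $\partial F\times\{0\}$. The space of tight contact structures on $H$ with this germ is non-empty and contractible.
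\end{theorem}

We call such an $H$ a \emph{standard handlebody}. Let $R$ be a ribbon with standard neighborhood $N$. A \emph{completion} of $R$ is a Legendrian graph $K\subset M\setminus\Int N$, whose univalent vertices lie on the dividing set of $\partial N$, such that the exterior of $N\cup K$ is a standard handlebody. Completions are the partial open book decompositions of $M\setminus\Int N$ in the sense of \cite{HKM}. Attaching the ribbon of $K$ to $R^+$ gives a page $R_K\supset R$. (If its Euler characteristic is not negative, we first stabilize.) In this language the classical theory reads as follows.

\begin{theorem}[Giroux \cite{Giroux}, Honda--Kazez--Mati\'c {\cite[Section~1]{HKM}}, see also \cite{BHH}]\label{thm:classical}
Let $(M,\xi)$ be a closed contact $3$-manifold.
\begin{itemize}
\item[(i)] Every ribbon has a completion.
\item[(ii)] Let $S$ be a page and $i\colon(S,h_S)\to(S',h')$ a stabilization with image in $\Int S'$. There is an embedding $j\colon S'\to M$ such that $j\circ i$ is the inclusion of $S$ and $j(S')$ is a page with monodromy $j_*h'$.
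\item[(iii)] If $K$ and $K'$ are two completions of a ribbon $R$, then $R_K$ and $R_{K'}$ have stabilizations that are smoothly isotopic relative to $R$.
\end{itemize}
\end{theorem}

Part (ii) is the usual realization of a stabilization by bands along boundary parallel Legendrian arcs. Part (iii) is the relative Giroux correspondence for $M\setminus\Int N$.

\section{Contact structures with prescribed pages}\label{sec:prescribed}

In this section, we fix a framed link $L\subset M$ and a nested sequence of surfaces, and we study the contact structures for which these surfaces are pages.

\subsection{Microfibrations}
A map is a \emph{microfibration} if every homotopy of a map from a disk, given with an initial lift, can be lifted for a short time. For example, an open subset of a product projects to each factor by a microfibration.

\begin{lemma}[Weiss {\cite[Lemma~2.2]{Weiss}}, Galatius--Randal-Williams {\cite[Proposition~2.8]{GRW}}]\label{lem:micro}
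\leavevmode
\begin{itemize}
\item[(i)] A microfibration with contractible fibers is an equivalence.
\item[(ii)] Let $Q_\bullet$ be a semi-simplicial set, $Z$ a Hausdorff space and $X_\bullet\subset Q_\bullet\times Z$ a semi-simplicial subspace that is open in each degree. Then $\|X_\bullet\|\to Z$ is a microfibration. In particular, it is an equivalence if the semi-simplicial set over each point of $Z$ is contractible.
\end{itemize}
\end{lemma}

\subsection{Liouville forms on a chain}
A \emph{chain} is a sequence $\tau=(S_0\subset\dots\subset S_p)$ of surfaces in $M$ such that
\begin{itemize}
\item $S_p$ is a fiber surface and $S_0$ contains a neighborhood of $L$ in $A$,
\item every component of $S_0\setminus L$ meets $\partial S_0$, and
\item every component of $S_{i+1}\setminus S_i$ meets $\partial S_{i+1}$.
\end{itemize}
By (F3), every simplex of the nerve of $\F(M;L)$ is a chain. Let $\Lambda(\tau)$ be the space of $1$-forms $\mu$ on $S_p$ that equal $p\,dq$ near $L$ and satisfy $d\mu>0$ on $S_p$ and $\mu>0$ on each $\partial S_i$.

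\begin{lemma}\label{lem:Liouville}
The space $\Lambda(\tau)$ is convex and non-empty.
\end{lemma}

\begin{proof}
Convexity is clear. For existence we use the strip forms familiar from Calabi's work on closed $1$-forms \cite{Calabi}. Every point $x\in S_p\setminus L$ lies on an embedded arc in $S_p\setminus L$ that starts just before $x$, ends on $\partial S_p$, and crosses the curves $\partial S_i$ only transversely and outward. To find it, travel inside the current layer $S_i\setminus S_{i-1}$ to a point of $\partial S_i$, cross there, and repeat. Curves $\partial S_i$ that touch at a point are tangent there with the same coorientation, so they are all crossed outward.

Take oriented coordinates $(s,u)$ on a thin strip along this arc, with the arc given by $u=0$ and oriented by $s$. Let $\mu_x=f(s)g(u)\,du$, where $g\geq0$ is a bump function, $f$ is non-decreasing and vanishes near the start, and $f'g>0$ at $x$. Then $d\mu_x\geq0$ everywhere and $\mu_x\geq0$ on every $\partial S_i$, and these inequalities are strict at $x$.

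Now take any $1$-form that equals $p\,dq$ near $L$. It satisfies the required inequalities near $L$. By compactness, adding a large multiple of a finite sum of forms $\mu_x$ makes it satisfy them everywhere.
\end{proof}

\subsection{Contractibility}
Let $\C(\tau)\subset\C(M;L)$ be the set of contact structures for which every $S_i$ is a ribbon and $S_p$ is a page. It is open by Lemma~\ref{lem:constant}.

\begin{proposition}\label{prop:chain}
The space $\C(\tau)$ is contractible. Moreover, every $\mu\in\Lambda(\tau)$ is the restriction of a contact form for some $\xi\in\C(\tau)$.
\end{proposition}

\begin{proof}
Write $S=S_p$. Let $\mathcal{A}$ be the space of contact forms $\alpha$ that equal $\alpha_0$ near $L$ and satisfy $\ker\alpha\in\C(\tau)$ and $d\alpha>0$ on $S$. We show that both maps in
\[
\C(\tau)\longleftarrow\mathcal{A}\longrightarrow\Lambda(\tau)
\]
are microfibrations with contractible fibers. The result then follows from Lemmas~\ref{lem:micro} and~\ref{lem:Liouville}.

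The left map is a microfibration with convex fibers, since $d\alpha>0$ is an open and convex condition. To see that the fibers are non-empty, take a contact form $\alpha_1$ for $\xi$ with $d\alpha_1>0$ on $S$. Let $\chi$ be a function that equals $0$ near $L$, equals $1$ outside a small neighborhood of $L$, and is a non-decreasing function of $|p|$ on $A$. For a large constant $c$, the form $\alpha=(1-\chi)\alpha_0+c\chi\alpha_1$ lies in $\mathcal{A}$. Indeed,
\[
d\alpha=(1-\chi)\,d\alpha_0+c\chi\,d\alpha_1+d\chi\wedge(c\alpha_1-\alpha_0),
\]
and the last term is a non-negative multiple of $d\chi\wedge\alpha_0$, which is non-negative on $S$.

The right map is restriction to $S$. Choose a continuous linear operator $E$ that extends $1$-forms from $S$ to $M$ and preserves vanishing near $L$. A homotopy $\mu_s$ that starts at $\alpha|_{TS}$ is lifted for a short time by $\alpha+E(\mu_s-\mu_0)$. So this map is a microfibration.

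It remains to study its fiber over $\mu$. Extend $\mu$ to a Liouville form on a slightly larger surface $S^+$. Fix tubular coordinates $S^+\times(-1,1)$ that agree with $(q,p,t)$ near $L$, and consider the contact form $dt+\mu$. Let $\alpha_z$ be a compact family in the fiber. The restrictions of the $\alpha_z$ to $S^+$ agree with $\mu$ to infinite order along $\partial S$. After a small deformation inside the fiber, they therefore agree with $\mu$ on a neighborhood of $S$ in $S^+$.

The Reeb flows of the $\alpha_z$ now give a family of tubular coordinates in which $\alpha_z=dt+\mu$. These agree with the fixed coordinates near $L$. By uniqueness of tubular neighborhoods, there is a family of ambient isotopies, fixing $S$ pointwise and supported away from $L$, after which $\alpha_z=dt+\mu$ in the fixed coordinates on a standard neighborhood $N$ of $S$ and slightly beyond.

Since $S$ is a fiber surface, $M\setminus\Int N$ is a product with the dividing set of Theorem~\ref{thm:handlebody}. By Lemma~\ref{lem:constant}(i), a contact form that equals $dt+\mu$ near $N$ lies in the fiber exactly when it is tight on this product. The choice of a form for a given contact structure is convex. Hence Theorem~\ref{thm:handlebody} shows that the fiber is non-empty and that the family $\alpha_z$ contracts in it.
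\end{proof}

\begin{corollary}\label{cor:allpages}
If $\tau=(S_0\leq\dots\leq S_p)$ is a simplex of $\F(M;L)$, then $\C(\tau)$ is the set of $\xi\in\C(M;L)$ for which every $S_i$ is a page.
\end{corollary}

\begin{proof}
We must show that if $P\leq S$ are ribbons and $S$ is a page, then $P$ is a page. For this we may forget $L$. Shrinking $P$ by the flow of $Y$, we may assume $P\subset\Int S$. By Proposition~\ref{prop:chain} and Lemma~\ref{lem:constant}(ii), it is enough to find one contact structure for which both $P$ and $S$ are pages.

By Proposition~\ref{prop:chain}, there is a contact structure for which $P$ is a page. Theorem~\ref{thm:classical}(ii) realizes the stabilization $P\to S$ by a page $S^*\supset P$ of this structure. By (F1), a diffeomorphism of $M$ carries $(S^*,P)$ to $(S,P)$, and we push the contact structure forward.
\end{proof}

\section{Posets of pages}\label{sec:posets}

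In this section, we prove the key result, Theorem~\ref{thm:key}. In Section~\ref{subsec:upper} we find common upper bounds for pages that lie in one ribbon. In Section~\ref{subsec:general} we show that one page can be moved so as to lie in a common ribbon with each of finitely many others. In Section~\ref{subsec:key} we combine the two statements.

\subsection{Upper bounds}\label{subsec:upper}

\begin{lemma}\label{lem:upper}
Let $R$ be a ribbon in $(M,\xi)$ and let $P_1,\dots,P_m\subset R$ be pages, $m\geq0$. There is a page $S\supset R$ such that $P_j\leq S$ for all $j$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:classical}(i), some page contains $R$ in its interior. By induction on $m$, it suffices to prove that if $P\subset\Int S$ are pages, then there is a page $S'$ with $S\leq S'$ and $P\leq S'$. By Theorem~\ref{thm:classical}(ii), it is enough to find an abstract stabilization of $S$ whose restriction to $P$ is a stabilization.

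This last statement does not mention $\xi$. So we may replace $\xi$ by any other element of $\C(P\subset S)$, formed with $L=\emptyset$. By Proposition~\ref{prop:chain} and Lemma~\ref{lem:constant}(ii), $P$ is still a page. Choose a contact structure that induces a Liouville form for which $S$ is obtained from $P$ by attaching Weinstein $1$-handles. The cores of these handles form a completion $K$ of $P$, and $P_K$ is isotopic to $S$ relative to $P$. Since $P$ is a page, the empty graph is also a completion. Now apply Theorem~\ref{thm:classical}(iii).
\end{proof}

\subsection{General position}\label{subsec:general}
Fix a ribbon $R$. The skeleton of a ribbon need not be a graph, and we will not be free to perturb all the ribbons involved. It is enough to perturb one.

\begin{lemma}\label{lem:generic}
Let $T,S_1,\dots,S_r$ be ribbons that contain $R$. Then $T$ can be deformed, through ribbons that contain $R$, so that $\Sk(T)\cap\Sk(S_k)\subset\Int R$ for all $k$.
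\end{lemma}

\begin{proof}
Adding a collar, we may assume $R\subset\Int T$. By Gray stability, any small perturbation of the characteristic foliation of $T$ that is supported away from $R$ is realized by a small isotopy of $T$ relative to $R$.

By Peixoto's theorem \cite{Peixoto}, we may thus assume that the foliation on $T\setminus\Int R$ is Morse--Smale. It has no sinks and no attracting closed orbits, because it expands area. Therefore $\Sigma=\Sk(T)\setminus\Int R$ is a finite union of singular points, closed orbits and stable separatrices of saddles. It meets $\partial R$ in finitely many points.

Each $\Sk(S_k)$ has zero area and is invariant under a flow transverse to $\partial R$. So it meets $\partial R$ in a null set. Perturb the foliation of $T$ in a collar just outside $\partial R$, so that the finite set $\Sigma\cap\partial R$ is rotated slightly and misses these null sets. Then the compact set $\Delta=\Sigma\cap\bigcup_k\Sk(S_k)$ is disjoint from $R$.

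Choose contact vector fields $v_1,\dots,v_d$, supported in $M\setminus R$, that span $TM$ along $\Delta$. For $a\in\R^d$, let $\psi_a$ be the composition of their flows for the times $a_1,\dots,a_d$. There are a neighborhood $U$ of $\Delta$ and a ball $V\subset\R^d$ around $0$ with two properties. First, $\psi_a(\Sigma\setminus U)$ misses every $\Sk(S_k)$ for $a\in V$. Second, $a\mapsto\psi_a(x)$ is a submersion on $V$ for $x\in U$.

Let $c$ be one of the finitely many orbits in $\Sigma$. The map $V\times(c\cap U)\to M$, $(a,x)\mapsto\psi_a(x)$, is a submersion. So the preimage of $\Int S_k$ is a manifold of dimension at most $d$, and the preimage of $\Sk(S_k)$ is a null set in it. The projection of this null set to $V$ is null. Hence, for almost every $a\in V$, the set $\psi_a(\Sigma)$ misses every $\Sk(S_k)$. Since $\psi_a$ is a contactomorphism that fixes $R$, the ribbon $\psi_a(T)$ is as required.
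\end{proof}

Next we shrink ribbons toward $R\cup\Sk$, in a way that respects inclusions. Fix a contact form and a Riemannian metric on $M$. These determine the vector field $Y$ on every surface, compatibly with inclusions. For a ribbon $S\supset R$ and $t\geq0$, put
\[
Z_t(S)=\varphi_{-t}(S)\setminus\Int R.
\]
These compact sets decrease to $\Sk(S)\setminus\Int R$ as $t\to\infty$.

\begin{lemma}\label{lem:shrink}
For each $t\geq0$ there is an operation $S\mapsto S^t$ on the ribbons that contain $R$ with the following properties.
\begin{itemize}
\item[(i)] $S^t$ is joined to $S$ by a path of ribbons that contain $R$ and are contained in $S$.
\item[(ii)] If $S_1\subset S_2$, then $S_1^t\subset S_2^t$.
\item[(iii)] The closure of $S^t\setminus R$ is contained in $Z_t(S)$.
\item[(iv)] $S^t$ depends continuously on $S$, $R$ and the contact form.
\end{itemize}
Moreover, if $Z_t(S)\cap Z_t(T)=\emptyset$, then $S^t\cup T^t$ is a ribbon.
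\end{lemma}

\begin{proof}
Every point of $S\setminus\Sk(S)$ is uniquely of the form $\varphi_{-s}(y)$ with $y\in\partial S$ and $s\geq0$. Let $\rho_S(y)\in[0,\infty]$ be the time at which the backward orbit of $y$ reaches $R$. Since $Y$ is transverse to $\partial R$, this function is continuous, and it is smooth where it is finite.

Choose a smooth function $m$ on $[0,\infty)$ such that $0\leq m'\leq1$, $m(s)=s$ for $s\leq t$, and $m$ is constant for $s\geq t+1$. Extend it by this constant to $\infty$. Then $m\circ\rho_S$ is smooth, and we define
\[
S^t=S\setminus\{\varphi_{-s}(y): y\in\partial S,\ 0\leq s<m(\rho_S(y))\}.
\]
The boundary of $S^t$ is a graph over $\partial S$ in the flow coordinates, so $S^t$ is a ribbon. It contains $R$ because $m(s)\leq s$. Replacing $m$ by $\varepsilon m$ for $\varepsilon\in[0,1]$ proves (i), and (iv) is clear from the formula.

A point of $S^t\setminus R$ either lies in $\Sk(S)$ or equals $\varphi_{-s}(y)$ with $m(\rho_S(y))\leq s<\rho_S(y)$. In the second case $\rho_S(y)>t$, so $s\geq t$. This proves (iii).

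For (ii), suppose that $z\in S_1$ does not lie in $S_2^t$. Then $z=\varphi_{-s}(y_2)$ with $y_2\in\partial S_2$ and $s<m(\rho_{S_2}(y_2))$. Its forward orbit leaves $S_1$ at a point $y_1=\varphi_{-d}(y_2)$ with $0\leq d\leq s$, and $\rho_{S_1}(y_1)=\rho_{S_2}(y_2)-d$. Since $m'\leq1$,
\[
s-d<m(\rho_{S_2}(y_2))-d\leq m(\rho_{S_1}(y_1)).
\]
So $z=\varphi_{-(s-d)}(y_1)$ does not lie in $S_1^t$.

Finally, suppose $Z_t(S)\cap Z_t(T)=\emptyset$. By (iii), the union $S^t\cup T^t$ coincides with $S^t$ outside $Z_t(T)$ and with $T^t$ outside $Z_t(S)$. It is therefore a smooth surface with positively transverse boundary, and Lemma~\ref{lem:union} applies.
\end{proof}

If $S$ is a page, then (i) and Lemma~\ref{lem:constant} show that $S^t$ is a page. The inclusion $S^t\to S$ is then isotopic to an isomorphism of open books. Hence $S^t\leq S$, and $S_1\leq S_2$ implies $S_1^t\leq S_2^t$.

\subsection{Contractibility of the poset of pages}\label{subsec:key}
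For Theorem~\ref{thm:moduli} we will need to work with germs of families. Fix a point $x_0$ of a disk and a continuous family of contact structures $\xi_x$ defined near $x_0$. The disk may be a single point, in which case germs are just surfaces.

A \emph{germ of ribbons} is a germ at $x_0$ of a continuous family of surfaces $S(x)$ such that $S(x_0)$ is a ribbon for $\xi_{x_0}$. Then $S(x)$ is a ribbon for $\xi_x$ for all $x$ near $x_0$. Germs of pages are defined in the same way. The relations $\subset$ and $\leq$ between germs are required to hold for all $x$ near $x_0$. If $S\subset S'$ as germs, then $S\leq S'$ as soon as $S(x_0)\leq S'(x_0)$.

Let $R$ be a germ of ribbons and $\mathcal{P}$ a finite set of germs of pages contained in $R$. Define the poset
\[
\T(R;\mathcal{P})=\{\text{germs of pages } S : R\subset S \text{ and } P\leq S \text{ for all } P\in\mathcal{P}\},
\]
ordered by $\leq$. We write $\T(R)$ if $\mathcal{P}$ is empty.

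\begin{theorem}\label{thm:key}
The poset $\T(R;\mathcal{P})$ is contractible.
\end{theorem}

\begin{proof}
We prove by induction on $k\geq-1$ that all of these posets are $k$-connected.

Choose a germ of a family of diffeomorphisms $\psi_x$ of $M$ with $\psi_{x_0}=\mathrm{id}$ and $\psi_x(R(x_0))=R(x)$. Every page $S\supset R(x_0)$ of $\xi_{x_0}$ extends to the germ of pages $\psi_x(S)$, which contains $R$. So Lemma~\ref{lem:upper} shows that $\T(R;\mathcal{P})$ is non-empty. This is the case $k=-1$.

Suppose that $k\geq0$ and that all the posets are $(k-1)$-connected. Write $\T=\T(R;\mathcal{P})$ and let $\mathcal{S}\subset\T$ be a finite subposet. It suffices to show that the inclusion $\iota$ of the $k$-skeleton of the order complex of $\mathcal{S}$ into that of $\T$ is null-homotopic.

\smallskip
\emph{Step 1: an auxiliary page.} Take any $T\in\T$. Apply Lemma~\ref{lem:generic} at $x_0$, and extend the deformed page to a germ by means of $\psi_x$. We obtain an element $T\in\T$ such that, at $x_0$,
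\[
\Sk(T)\cap\Sk(S)\subset\Int R\qquad\text{for all } S\in\mathcal{S}.
\]
For large $t$, the compact sets $Z_t(T)$ and $Z_t(S)$ are then disjoint at $x_0$ for all $S\in\mathcal{S}$. They remain disjoint for $x$ near $x_0$. Apply Lemma~\ref{lem:shrink} for each $x$, with a continuous family of contact forms. We obtain $T^t\in\T$ and an order preserving map $\mathcal{S}\to\T$, $S\mapsto S^t$, such that $S^t\leq S$ and each $S^t\cup T^t$ is a germ of ribbons.

\smallskip
\emph{Step 2: moving into a cone.} For $S\in\mathcal{S}$, let
\[
\mathcal{U}(S)=\T\bigl(S^t\cup T^t;\{S^t,T^t\}\bigr).
\]
By transitivity of $\leq$, this is the intersection of the two cones $\T_{\geq S^t}$ and $\T_{\geq T^t}$. It is $(k-1)$-connected by the inductive hypothesis. Moreover, $S_1\leq S_2$ implies $\mathcal{U}(S_2)\subset\mathcal{U}(S_1)$.

Assign to each simplex $S_0<\dots<S_p$ of $\mathcal{S}$ the subposet $\mathcal{U}(S_0)$. A face is assigned a smaller subposet. Hence we can construct, cell by cell, a map $g$ from the $k$-skeleton to the order complex of $\T$ that sends each such simplex into $\mathcal{U}(S_0)$.

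Both $\iota$ and $g$ send the simplex $S_0<\dots<S_p$ into the cone $\T_{\geq S_0^t}$. These cones are contractible, and again a face is assigned a smaller one. So $\iota$ and $g$ are homotopic, by a second cell by cell construction. But the whole image of $g$ lies in the cone $\T_{\geq T^t}$. Therefore $\iota$ is null-homotopic.
\end{proof}

\section{Spaces of contact structures and contactomorphisms}\label{sec:proofs}

In this section, we prove the results stated in the introduction. We fix a framed link $L\subset M$ and write $\F=\F(M;L)$ and $\C=\C(M;L)$. Let $A_\varepsilon=\{|p|\leq\varepsilon\}\subset A$. For every $\xi\in\C$, this is a ribbon when $\varepsilon$ is small. By Stokes' theorem, every page of $\xi$ that contains such an $A_\varepsilon$ lies in $\F$.

\subsection{Proof of Theorem~\ref{thm:poset}}
Let $N_\bullet\F$ be the nerve of $\F$, and let
\[
X_p=\{(\tau,\xi)\in N_p\F\times\C:\xi\in\C(\tau)\}.
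\]
By Corollary~\ref{cor:allpages}, this is a semi-simplicial subspace, and it is open in each degree. By Proposition~\ref{prop:chain}, the projection $X_\bullet\to N_\bullet\F$ is a levelwise equivalence. So $\|X_\bullet\|\simeq B\F$.

Over a point $\xi\in\C$ we find the nerve of the poset of pages of $\xi$ that lie in $\F$. This poset is the increasing union of the posets $\T(A_\varepsilon)$ as $\varepsilon\to0$. It is contractible by Theorem~\ref{thm:key}, applied with no parameters. By Lemma~\ref{lem:micro}(ii), the projection $\|X_\bullet\|\to\C$ is an equivalence. \qed

\subsection{From germs to families}
The diffeomorphism group does not act continuously on the discrete poset $\F$. To take the quotient by this group, we need a version of the previous proof in which the surfaces may move. The following lemma reduces it to the statement about germs.

\begin{lemma}\label{lem:germs}
Let $\pi\colon E\to C$ be a map, and let $\leq$ be a preorder on $E$ such that comparable points have the same image. Let $E_\bullet$ be its nerve, with $E_p\subset E^{p+1}$. Suppose that for every map $g\colon\D^k\to C$ and every $x\in\D^k$, the preordered set of germs at $x$ of lifts of $g$ to $E$ is contractible. Then $\|E_\bullet\|\to C$ is an equivalence.
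\end{lemma}

\begin{proof}
Consider maps $f\colon\partial\D^k\to\|E_\bullet\|$ and $g\colon\D^k\to C$ such that $g$ extends the projection of $f$. We must solve this lifting problem up to homotopy.

The space $\|E_\bullet\|$ is equivalent to the realization of the diagonal of the singular complex of $E_\bullet$; see \cite{ERW}. By simplicial approximation, we may therefore assume that $f$ has the following form. There is an ordered triangulation of $\partial\D^k$, and for each vertex $v$ a lift $s_v$ of $g$ over the open star $O_v$, such that $s_v\leq s_w$ on $O_v\cap O_w$ for $v<w$, and
\[
f(x)=\sum_v\rho_v(x)\,s_v(x).
\]
At first the $\rho_v$ are the barycentric coordinates. After a linear homotopy they form a partition of unity with $\operatorname{supp}\rho_v\subset O_v$. We may also assume that $g$ is radially constant near $\partial\D^k$. Then the $s_v$ extend to lifts over open subsets of $\D^k$ that satisfy the same inequalities.

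Let $Q_p$ be the set of all $(p+1)$-tuples of lifts of $g$, each defined on some open subset of $\D^k$. Let $X_p\subset Q_p\times\D^k$ consist of the pairs $((s_0,\dots,s_p),x)$ such that the $s_i$ are defined and satisfy $s_0\leq\dots\leq s_p$ on a neighborhood of $x$. This is an open semi-simplicial subspace. Over $x$ it is the nerve of a preordered set which is equivalent, as a category, to the set of germs of lifts at $x$. By Lemma~\ref{lem:micro}(ii), the space $\|X_\bullet\|$ is equivalent to $\D^k$, and so it is contractible.

Evaluation gives a map $\|X_\bullet\|\to\|E_\bullet\|$ that covers $g$. The formula for $f$ lifts it to a section of $\|X_\bullet\|\to\D^k$ over $\partial\D^k$. Extend this section to a map $\D^k\to\|X_\bullet\|$ and evaluate. The result extends $f$, and its projection to $C$ is homotopic to $g$ relative to the boundary.
\end{proof}

\subsection{A topological model for \texorpdfstring{$\OB_n$}{OB}}
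Let $n$ be the number of components of $L$. Let $G$ be the group of orientation preserving diffeomorphisms of $M$ that are the identity near $L$. Define a topological category $\mathcal{O}$ whose set of objects is the discrete set $\F$, with morphism spaces
\[
\mathcal{O}(S,S')=\{\phi\in G:\phi(S)\leq S'\}
\]
and the composition of $G$.

Each object of $\OB_n$ determines a $3$-manifold with a parametrized link, framed by the page. By (F2), the diffeomorphism type of this framed link is constant on each component of $\OB_n$. Let $\OB_n[M,L]$ be the union of the components for which it is the type of $(M,L)$.

\begin{lemma}\label{lem:category}
The assignment $S\mapsto(S,h_S,L)$, $\phi\mapsto\phi|_S$ induces an equivalence $B\mathcal{O}\simeq B\OB_n[M,L]$.
\end{lemma}

\begin{proof}
Let $\Emb_L(S,S')$ be the space of orientation preserving embeddings that are the identity near $L$. By isotopy extension, the restriction map $\mathcal{O}(S,S')\to\Emb_L(S,S')$ is a Serre fibration. By (F1) and (F2), its image is the union of the components that consist of stabilizations. These components are the morphisms in $\OB_n$, because the germ of a collar of $L$ is a contractible choice.

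A non-empty fiber is homeomorphic to the group of $\phi\in G$ that fix $S$ pointwise. This is equivalent to the group of diffeomorphisms of the handlebody $M\setminus\Int N$ relative to its boundary, where $N$ is a regular neighborhood of $S$. That group is contractible by Hatcher \cite{Hatcher76,Hatcher83}.

We claim that each component in the image is contractible too. We may restrict to embeddings $i$ into $\Int S'$. Put $W=S'\setminus\Int i(S)$. The component of $i$ is the base of a fibration. Its total space is a union of components of the group of diffeomorphisms of $S'$ that fix $\partial S'$ and a neighborhood of $L$. Its fiber is a union of components of $\Diff(W,\partial W)$. Both groups have contractible components \cite{ES,Gramain}. So the claim follows if the mapping class group of $W$ injects into that of $S'$, both taken relative to the boundary. This holds by \cite{PR}, because the complement of $W$ is connected and has negative Euler characteristic.

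Thus $\mathcal{O}\to\pi_0\mathcal{O}$ is an equivalence on morphism spaces, and the functor $\pi_0\mathcal{O}\to\OB_n[M,L]$ is fully faithful. It is essentially surjective by the definition of $\OB_n[M,L]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moduli}}
Give $\widetilde{\F}=\F\times G$ the product of the discrete topology and the topology of $G$. Preorder it by declaring $(S,\phi)\leq(S',\phi')$ if $\phi(S)\leq\phi'(S')$. The group $G$ acts on the second factor, and the nerve satisfies $\widetilde{\F}_p\cong G\times N_p\mathcal{O}$ equivariantly. Hence
\begin{equation}\label{eq:quotient}
\|\widetilde{\F}_\bullet\|\hq G\simeq B\mathcal{O}.
\end{equation}

Let $E\subset\widetilde{\F}\times\C$ be the open set of triples $(S,\phi,\xi)$ such that $\phi(S)$ is a page of $\xi$. Two points of $E$ are compared as in $\widetilde{\F}$ when they have the same $\xi$, and are incomparable otherwise. We obtain $G$-equivariant maps
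\[
\|\widetilde{\F}_\bullet\|\longleftarrow\|E_\bullet\|\longrightarrow\C.
\]

The space $E_p$ is open in $\widetilde{\F}_p\times\C$. By Corollary~\ref{cor:allpages} and Proposition~\ref{prop:chain}, its fibers over $\widetilde{\F}_p$ are contractible. So the left map is an equivalence, by Lemma~\ref{lem:micro}(i).

For the right map, consider a family $\xi_x$ in $\C$ parametrized by a disk, and a point $x_0$ of the disk. A germ $(S,\phi_x)$ of a lift to $E$ gives the germ of pages $\phi_x(S)$, which contains $A_\varepsilon$ for some $\varepsilon$. By isotopy extension, every germ of pages that contains some $A_\varepsilon$ arises in this way. So the preordered set of germs of lifts is equivalent, as a category, to the increasing union of the posets $\T(A_\varepsilon)$. This union is contractible by Theorem~\ref{thm:key}. By Lemma~\ref{lem:germs}, the right map is an equivalence.

Passing to homotopy quotients and using \eqref{eq:quotient} and Lemma~\ref{lem:category}, we obtain
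\begin{equation}\label{eq:main}
B\OB_n[M,L]\simeq\C(M;L)\hq G.
\end{equation}
By Gray stability, each $G$-orbit in $\C(M;L)$ is a union of path components, and the map from $G$ onto the orbit of $\xi$ is a Serre fibration with fiber $\Cont(M,\xi;L)$. Hence the right side of \eqref{eq:main} is the disjoint union of the spaces $B\Cont(M,\xi;L)$, one for each orbit.

The orbits are the isomorphism classes of contact manifolds with a parametrized Legendrian link whose underlying framed link is $(M,L)$. Indeed, every Legendrian link has a standard neighborhood, and a contactomorphism that fixes it pointwise can be deformed to be the identity near it \cite[Lemma~3.4]{FM}. (That lemma is stated for $\NS^3$, but its proof is local.) Taking the union over all diffeomorphism types of $(M,L)$ proves the theorem. \qed

\subsection{Proof of Corollary~\ref{cor:mcg}}
The first statement is Theorem~\ref{thm:moduli} on fundamental groups. For the second, it suffices to show that any two morphisms of $\OB_n$ with a common source can be completed to a commutative square. Every zigzag of morphisms is then homotopic to one of the form $j^{-1}i$.

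Realize the source as a page $S$. By Theorem~\ref{thm:classical}(ii), the two morphisms are realized by inclusions of pages $S\leq S_1$ and $S\leq S_2$. Apply Lemmas~\ref{lem:generic} and~\ref{lem:shrink} with $R=S$. They deform $S_1$ and $S_2$, through pages that contain $S$, until $S_1\cup S_2$ is a ribbon. Lemma~\ref{lem:upper} then gives a page $S_3$ with $S_1\leq S_3$ and $S_2\leq S_3$. The square of inclusions commutes. \qed

\subsection{Proof of Corollary~\ref{cor:Leg}}
All the maps in the proof of \eqref{eq:main} are compatible with forgetting $L$. So the map $B\OB_n(M,\xi)\to B\OB(M,\xi)$ is identified with
\[
\bigsqcup_{L}B\Cont(M,\xi;L)\longrightarrow B\Cont(M,\xi),
\]
where $L$ runs over the orbits of $\Cont(M,\xi)$ on $\Leg_n(M,\xi)$. By Legendrian isotopy extension, each orbit is a union of components, and the map from $\Cont(M,\xi)$ onto it is a Serre fibration. The stabilizer of $L$ is equivalent to $\Cont(M,\xi;L)$ by \cite[Lemma~3.4]{FM}. Therefore
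\[
B\OB_n(M,\xi)\simeq\Leg_n(M,\xi)\hq\Cont(M,\xi),
\]
which gives the fiber sequence.

For the standard sphere, the inclusion $\U(2)\to\Cont(\NS^3,\xi_{\std})$ is an equivalence \cite{EM}. The group $\U(2)$ acts simply transitively on the unit vectors of $\xi_{\std}$. Evaluating the position and direction of the first component at one point, we see that $\Leg_n(\NS^3,\xi_{\std})$ is equivariantly the product of $\U(2)$ with the space of long Legendrian links. The homotopy quotient is thus the space of long Legendrian links, and the result follows. \qed

\begin{thebibliography}{99}

\bibitem{BD} A. Beilinson and V. Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications 51, 2004.

\bibitem{BHH} J. Breen, K. Honda and Y. Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem{Calabi} E. Calabi, \emph{An intrinsic characterization of harmonic one-forms}, in: Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 101--117.

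\bibitem{CN} G. Corrigan and I. Nonino, \emph{Motion groups, Legendrian links, and non-trivial loops of embeddings}, arXiv:2610.10804.

\bibitem{ES} C. J. Earle and A. Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. 4 (1970), 169--185.

\bibitem{ERW} J. Ebert and O. Randal-Williams, \emph{Semisimplicial spaces}, Algebr. Geom. Topol. 19 (2019), 2099--2150.

\bibitem{Eliashberg} Y. Eliashberg, \emph{Contact $3$-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier 42 (1992), 165--192.

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{The space of tight contact structures on $\R^3$ is contractible}, arXiv:2108.09452.

\bibitem{FMP} E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas, \emph{Spaces of tight contact structures in dimension $3$}, arXiv:2012.14948.

\bibitem{FM} E. Fern\'andez and H. Min, \emph{Spaces of Legendrian cables and Seifert fibered links}, arXiv:2310.12385.

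\bibitem{FME} E. Fern\'andez and J. Mu\~noz-Ech\'aniz, \emph{Exotic Dehn twists on sums of two contact $3$-manifolds}, Geom. Topol. 29 (2025).

\bibitem{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018), 215--264.

\bibitem{Giroux} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem{GM} E. Giroux and P. Massot, \emph{On the contact mapping class group of Legendrian circle bundles}, Compos. Math. 153 (2017), 294--312.

\bibitem{Gramain} A. Gramain, \emph{Le type d'homotopie du groupe des diff\'eomorphismes d'une surface compacte}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 53--66.

\bibitem{Hatcher76} A. Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible $3$-manifolds}, Topology 15 (1976), 343--347.

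\bibitem{Hatcher83} A. Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq\mathrm{O}(4)$}, Ann. of Math. 117 (1983), 553--607.

\bibitem{HKM} K. Honda, W. H. Kazez and G. Mati\'c, \emph{The contact invariant in sutured Floer homology}, Invent. Math. 176 (2009), 637--676.

\bibitem{Kalman} T. K\'alm\'an, \emph{Contact homology and one parameter families of Legendrian knots}, Geom. Topol. 9 (2005), 2013--2078.

\bibitem{LV} J. Licata and V. V\'ertesi, \emph{The Giroux correspondence in dimension $3$}, arXiv:2408.01079.

\bibitem{MA} J. Mart\'inez-Aguinaga, \emph{Families of knots that cannot be made Legendrian parametrically}, arXiv:2609.18492.

\bibitem{PR} L. Paris and D. Rolfsen, \emph{Geometric subgroups of mapping class groups}, J. Reine Angew. Math. 521 (2000), 47--83.

\bibitem{Peixoto} M. M. Peixoto, \emph{Structural stability on two-dimensional manifolds}, Topology 1 (1962), 101--120.

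\bibitem{Segal} G. Segal, \emph{Classifying spaces related to foliations}, Topology 17 (1978), 367--382.

\bibitem{Stallings} J. Stallings, \emph{Constructions of fibred knots and links}, Proc. Sympos. Pure Math. 32, Part 2, AMS, 1978, 55--60.

\bibitem{Torisu} I. Torisu, \emph{Convex contact structures and fibered links in $3$-manifolds}, Internat. Math. Res. Notices (2000), no. 9, 441--454.

\bibitem{Weiss} M. Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. 7 (2005), 185--195.

\end{thebibliography}

\end{document}
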